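\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Uniform rectifiability of quasiminimal surfaces]
{Uniform rectifiability of quasiminimal surfaces in metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend to metric spaces the theorems of David and Semmes on uniform rectifiability of quasiminimal surfaces. Quasiminimal sets of dimension $k$ are shown to be uniformly rectifiable in every complete doubling space that is Lipschitz $(k-1)$-connected. The same holds for quasiminimal boundaries in Ahlfors $n$-regular, linearly locally contractible oriented $n$-manifolds, and in particular for every strong $A_\infty$-weight. Both results come from a quantitative inverse function theorem: an essential $1$-Lipschitz map from a compact metric space of finite $\Ha^k$-measure onto the $k$-cube has a Lipschitz right inverse off a small set, with bounds that depend on the space only through its measure.
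\end{abstract}

\maketitle

\section{Introduction}

A surface is quasiminimal if no local modification reduces its area by more than a fixed factor. This notion is invariant under bi-Lipschitz maps, so the best regularity one can expect is of bi-Lipschitz type. David and Semmes showed that Euclidean quasiminimal surfaces do have such regularity. They are uniformly rectifiable: in every ball, a fixed proportion of the surface is a bi-Lipschitz image of a subset of $\R^k$. This was proved for boundaries of sets in~\cite{DS1}, and for Almgren's quasiminimal sets of any codimension in~\cite{DS3}.

Kinnunen, Korte, Lorent and Shanmugalingam~\cite{KKLS} took up the question in metric spaces with a doubling measure and a Poincar\'e inequality, and obtained density estimates, porosity and bounds for the Minkowski content. Their test case for rectifiability was $\R^n$ with the metric of a strong $A_\infty$-weight. There they showed that a quasiminimal boundary is rectifiable in the Euclidean sense outside two exceptional sets. The theorems of David and Semmes cannot be transported to this space, since it need not admit a bi-Lipschitz embedding into any Euclidean space~\cite{Se2,La}.

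In this paper we prove metric versions of both uniform rectifiability theorems. Theorem~\ref{thm:almgren} states that a $k$-dimensional quasiminimal set in a complete, doubling, Lipschitz $(k-1)$-connected space is uniformly rectifiable. No assumption is made on the codimension, and not even Ahlfors regularity of the set is assumed. The theorem applies to every solution of Reifenberg's Plateau problem in such a space, for example in the Heisenberg group $\mathbb H^n$ for $k\le n$. Theorem~\ref{thm:boundary} states that a quasiminimal set in the sense of~\cite{KKLS} has uniformly rectifiable boundary whenever the ambient space is an Ahlfors $n$-regular, linearly locally contractible oriented $n$-manifold. This settles the rectifiability problem for all strong $A_\infty$-weights, in the metric of the weight and with no exceptional set.

The main step is a statement that does not involve quasiminimality. Let $Y$ be any compact metric space with $\Ha^k(Y)\le M$, and let $f:Y\to[0,1]^k$ be $1$-Lipschitz and topologically essential. We show in Theorem~\ref{thm:section} that $f$ has a right inverse on a set of measure $1-\eps$, with Lipschitz constant at most $C(k)M^6\eps^{-7}$. The space $Y$ need not be doubling or a manifold, and no density bound is required. We deduce in Theorem~\ref{thm:width} that an Ahlfors regular space is uniformly rectifiable as soon as the Urysohn width of each ball is comparable to its radius. The last three sections verify this condition for quasiminimal surfaces.

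The closest earlier results are the following. Bi-Lipschitz pieces were obtained from topological information by G.~David~\cite{Da} and in~\cite{DJ,JKV,DS3}, for sets in Euclidean spaces. G.~C.~David~\cite{GCD} proved that Ahlfors $n$-regular, linearly locally contractible oriented $n$-manifolds are themselves uniformly rectifiable; see also~\cite{BMW} for an integral current structure on these spaces, and~\cite{HVV} for spaces with Ricci curvature bounds. A quasiminimal boundary is a null set in the ambient space and need not be a manifold, so the theorem of~\cite{GCD} does not reach it. For general metric spaces, the work of Bate~\cite{Ba}, David and Le Donne~\cite{DL}, and Bate and Weigt~\cite{BW} shows that a compact space of topological dimension $k$ and finite $\Ha^k$-measure has a rectifiable part of positive measure. That result is qualitative. Theorem~\ref{thm:section} makes it quantitative, by an elementary argument. The theory of uniformly rectifiable metric spaces is due to Bate, Hyde and Schul~\cite{BHS}. By their results, the surfaces considered here are close to $k$-dimensional normed spaces at most locations and scales.

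Several ingredients of the proofs are borrowed. The control of fibers by a maximal function on the target comes from the rectifiability theory of currents~\cite{JS,AK1}, and the pencils of paths from Semmes~\cite{Se1}. The removal of points at a bounded number of critical scales is in the spirit of Jones~\cite{Jo}. Section~\ref{sec:almgren} follows the plan of~\cite{DS3}, with a randomized Federer--Fleming projection related to that of White~\cite{Wh}.

Some topological hypothesis is needed. A vertical half-space in $\mathbb H^1$ minimizes perimeter, but its boundary is purely $3$-unrectifiable~\cite{AK2}. Carnot groups have their own notion of rectifiable hypersurface, for which we refer to the recent preprint~\cite{Car}. We do not discuss the John condition of~\cite{DS1}, which can fail in the generality of~\cite{KKLS}; see~\cite{KLR}.

\section{Preliminaries}

Throughout, $k\ge1$ is an integer, $I^k=[0,1]^k$, $|D|$ is the Lebesgue measure of $D$, and $\Ha^k$ is the Hausdorff measure. Open and closed balls are written $B(x,r)$ and $\overline B(x,r)$, and $\tau B(x,r)=B(x,\tau r)$. A metric space is \emph{doubling} if every ball can be covered by a bounded number of balls of half the radius. In a complete doubling space closed balls are compact. The letter $C$ stands for constants that depend only on the data of the statement being proved.

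\begin{definition}\label{def:UR}
A set $Y$ contains a $k$-dimensional \emph{$C$-piece of size $r$} if there are a compact set $D\subset[0,r]^k$ with $|D|\ge r^k/2$ and a $C$-bi-Lipschitz map of $D$ into $Y$. Let $\Om$ be an open subset of a metric space $X$. A relatively closed set $S\subset\Om$ is \emph{uniformly $k$-rectifiable in $\Om$}, with constant $C$, if
\[
\Ha^k(S\cap B(x,r))\le Cr^k
\]
and $S\cap B(x,r)$ contains a $C$-piece of size $r$, whenever $x\in S$, $0<r<\diam(X)/C$ and $B(x,Cr)\subset\Om$.
\end{definition}

Such a set also satisfies the lower bound $\Ha^k(S\cap B(x,r))\ge r^k/C$. By Lebesgue differentiation it is countably $k$-rectifiable.

We use Eilenberg's inequality~\cite[2.10.25]{Fe}: if $0\le m\le k$ and $h$ is an $L$-Lipschitz map from a metric space $Z$ into $\R^m$ or $S^m$, then
\begin{equation}\label{eq:eil}
\int^*\Ha^{k-m}(h^{-1}(y))\,d\Ha^m(y)\le CL^m\Ha^k(Z).
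\end{equation}

Let $Y$ be a compact metric space. A continuous map $f:Y\to I^k$ is \emph{essential} if no continuous map $Y\to\partial I^k$ agrees with $f$ on $f^{-1}(\partial I^k)$. If $\Ha^k(Y)<\infty$, then $Y$ has topological dimension at most $k$ by Szpilrajn's theorem. In that case Hopf's extension theorem says that $f$ is essential if and only if
\begin{equation}\label{eq:hopf}
f^*:\check H^k(I^k,\partial I^k;\Z)\to\check H^k(Y,f^{-1}(\partial I^k);\Z)
\quad\text{is not zero.}
\end{equation}
Both theorems can be found in~\cite[Chapters VII and VIII]{HW}.

The \emph{Urysohn width} $W_{k-1}(Y)$ is the infimum of the numbers $w$ for which $Y$ has a finite cover by relatively open sets of diameter at most $w$, with no point lying in more than $k$ of the sets. It is monotone under inclusion.

A space $X$ is \emph{Lipschitz $m$-connected} if there is $C$ such that, for $0\le l\le m$, every $L$-Lipschitz map $S^l\to X$ has a $CL$-Lipschitz extension to the unit ball of $\R^{l+1}$. Normed spaces and CAT(0) spaces have this property for all $m$, and $\mathbb H^n$ has it for $m=n-1$; see~\cite{LS,WY}.

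The space $X$ is \emph{linearly locally contractible}, with constant $A\ge1$, if every ball $B(x,r)$ with $r<\diam(X)/A$ is contractible in $B(x,Ar)$. If such an $X$ is a topological $n$-manifold, there is $C=C(A,n)$ for which the following hold when $w<\diam(X)/C$; see~\cite{Pe} and~\cite[Section~5]{Se1}.
\begin{enumerate}
\item[(L1)] Suppose that a map from the vertices of a finite complex of dimension at most $n$ into $X$ sends adjacent vertices to points at distance at most $w$. Then it has a continuous extension under which every simplex has an image of diameter at most $Cw$.
\item[(L2)] Two continuous maps from a compact subset of $X$ into $X$ at uniform distance at most $w$ are joined by a homotopy whose tracks have diameter at most $Cw$.
\end{enumerate}

\section{Lipschitz sections}

The main result of this section is Theorem~\ref{thm:section}. Throughout the section $Y$ is a compact metric space with $\Ha^k(Y)\le M$, where $M\ge1$, and $f:Y\to I^k$ is essential and $1$-Lipschitz. Constants depend only on $k$.

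Write $F_y=f^{-1}(y)$ and $\nu(E)=\Ha^k(f^{-1}(E))$. For $\lambda\ge1$, let $G_\lambda$ be the Borel set of points $y\in(0,1)^k$ such that
\[
\#F_y\le\lambda\qquad\text{and}\qquad\nu(\overline B(y,r))\le\lambda r^k\quad\text{for all }r>0.
\]
By~\eqref{eq:eil} and the weak type inequality for the maximal function,
\begin{equation}\label{eq:good}
|I^k\setminus G_\lambda|\le CM/\lambda.
\end{equation}
We need two lemmas on the fibers over $G_\lambda$.

\begin{lemma}\label{lem:path}
Any two distinct points $y,y'\in G_\lambda$ are joined by a path $\gamma$ in $(0,1)^k$ with
\[
\Ha^1(f^{-1}(\gamma))\le C_0\lambda|y-y'|,
\]
where $C_0=C_0(k)$.
\end{lemma}

\begin{proof}
Let $r=|y-y'|$ and, for $i\ge0$, let
\[
A_i=\{z:2^{-i}r<|z-y|\le2^{1-i}r\}.
\]
On $f^{-1}(A_i)$ the map $x\mapsto(f(x)-y)/|f(x)-y|$ is $2^{i+1}r^{-1}$-Lipschitz. The fiber $F_y$ is finite, so~\eqref{eq:eil} gives
\begin{align*}
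\int^*_{S^{k-1}}\Ha^1\big(f^{-1}([y,y+2re])\big)\,d\Ha^{k-1}(e)
&\le C\sum_{i\ge0}(2^i/r)^{k-1}\nu(A_i)\\
&\le C\lambda r.
\end{align*}
Hence the set of $z\in B(y,2r)$ with $\Ha^1(f^{-1}([y,z]))>T$ has outer measure at most $C\lambda r^{k+1}/T$. The same holds with $y'$ in place of $y$. The set $B(y,r)\cap(0,1)^k$ lies in both $B(y,2r)$ and $B(y',2r)$, and has measure at least $r^k/C$. If $T$ is a large multiple of $\lambda r$, it therefore contains a point $z$ outside both exceptional sets. Take $\gamma=[y,z]\cup[z,y']$.
\end{proof}

The next lemma attaches a local degree to each point of a finite fiber. Since $Y$ is not a manifold, the degree takes its values in a cohomology group of $Y$.

\begin{lemma}\label{lem:weights}
There are an abelian group $\Gamma$ and weights $\theta(x)\in\Gamma$, defined for $x\in f^{-1}(G_\lambda)$, such that $\theta(A)=\sum_{x\in A}\theta(x)$ has the following properties.
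\begin{enumerate}
\item[(i)] $\theta(F_y)\ne0$ for every $y\in G_\lambda$.
\item[(ii)] If $y,y'\in G_\lambda$ and $F_y\cup F_{y'}=A\cup A'$ with $\dist(A,A')>C_0\lambda|y-y'|$, then $\theta(A\cap F_y)=\theta(A\cap F_{y'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=f^{-1}((0,1)^k)$, and let
\[
\Gamma=\check H^k_c(U;\Z)=\check H^k(Y,f^{-1}(\partial I^k);\Z).
\]
Suppose that $V\subset U$ is open and that $y\in(0,1)^k\setminus f(\partial V)$. Choose an open ball $B\subset(0,1)^k\setminus f(\partial V)$ containing $y$. The map $f:V\cap f^{-1}(B)\to B$ is proper. We pull back the positive generator of $\check H_c^k(B;\Z)$, extend the result by zero to $U$, and call the class so obtained $\deg(V,y)\in\Gamma$.

Proper pull-back commutes with extension by zero. Thus $\deg(V,y)$ does not depend on $B$, and is locally constant in $y$. By~\eqref{eq:hopf}, $\deg(U,y)\ne0$.

For $y\in G_\lambda$ and $x\in F_y$, put $\theta(x)=\deg(V_x,y)$, where $V_x$ is a small open neighborhood of $x$. If $B$ is small, then $V\cap f^{-1}(B)$ is a disjoint union of small open neighborhoods of the points of $V\cap F_y$. It follows that $\theta(x)$ does not depend on $V_x$, and that
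\[
\deg(V,y)=\theta(V\cap F_y).
\]
The case $V=U$ is (i).

For (ii) we may assume that $y\ne y'$. Let $\gamma$ be the path of Lemma~\ref{lem:path}. The diameter of a connected set is at most its $\Ha^1$-measure, so no component of the compact set $f^{-1}(\gamma)$ meets both $A$ and $A'$. Hence $f^{-1}(\gamma)$ is the union of two disjoint compact sets, one containing $A$ and the other containing $A'$. Let $V,V'\subset U$ be disjoint open neighborhoods of these two sets. Then $f(\partial V)$ does not meet $\gamma$, and so $\deg(V,y)=\deg(V,y')$. This is (ii).
\end{proof}

\begin{theorem}\label{thm:section}
Let $Y$ be a compact metric space with $\Ha^k(Y)\le M$, where $M\ge1$, and let $f:Y\to I^k$ be essential and $1$-Lipschitz. For every $0<\eps<1$ there are a compact set $D\subset I^k$ with $|D|\ge1-\eps$ and a map $g:D\to Y$ such that $f(g(y))=y$ and
\[
|y-y'|\le d(g(y),g(y'))\le C(k)M^6\eps^{-7}|y-y'|
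\]
for all $y,y'\in D$.
\end{theorem}

\begin{proof}
By~\eqref{eq:good} we can choose an integer $\lambda\le CM/\eps$ so that $G=G_\lambda$ has measure at least $1-\eps/4$. Put
\[
b=2\lambda\qquad\text{and}\qquad\delta_j=2\sqrt k\,C_0\lambda\,b^{-j},\quad j\in\Z.
\]
For $y\in G$, a \emph{$j$-cluster} of $F_y$ is a class of the equivalence relation on $F_y$ generated by $d(x,x')\le\delta_{j-1}$. Since $\#F_y\le b/2$, a $j$-cluster has diameter at most $\delta_{j-2}/2$.

We first show that clusters of nonzero weight persist.

\smallskip
\noindent\emph{Claim. Let $y,y'\in G$ with $|y-y'|\le2\sqrt k\,b^{-j}$, and let $A$ be a $j$-cluster of $F_y$ with $\theta(A)\ne0$. Then $F_{y'}$ has a $(j+1)$-cluster of nonzero weight, all of whose points are within distance $\delta_{j-1}$ of $A$.}
\smallskip

Let $\widetilde A$ be the set of points of $F_y\cup F_{y'}$ that can be joined to $A$ by a chain in $F_y\cup F_{y'}$ with steps of length at most $\delta_j$. This union has at most $b$ points. So every point of $\widetilde A$ is within $b\delta_j=\delta_{j-1}$ of $A$, and consequently $\widetilde A\cap F_y=A$. The distance from $\widetilde A$ to the rest of $F_y\cup F_{y'}$ exceeds $\delta_j$, and Lemma~\ref{lem:weights}(ii) gives
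\[
\theta(\widetilde A\cap F_{y'})=\theta(A)\ne0.
\]
Since $\widetilde A\cap F_{y'}$ is a union of $(j+1)$-clusters, one of them has nonzero weight. This proves the claim.

Next we construct a section over all of $G$. Fix $t\in[0,1)^k$, to be chosen later. For $j\ge0$, let $\mathcal D_j$ be the family of cubes $t+b^{-j}(z+[0,1)^k)$ with $z\in\Z^k$, and let $\mathcal D_{-1}=\{\R^k\}$. For each $Q\in\mathcal D_j$ that meets $G$, pick $y_Q\in Q\cap G$. We select a $j$-cluster $A_Q$ of $F_{y_Q}$ with nonzero weight, by induction on $j$. For $j=-1$ there is one by Lemma~\ref{lem:weights}(i). If $Q'\in\mathcal D_{j+1}$ is contained in $Q\in\mathcal D_j$, we obtain $A_{Q'}$ from $A_Q$ by the claim.

Let $y\in G$, and let $Q_j(y)$ be the member of $\mathcal D_j$ containing $y$. Every point of $A_{Q_{j+1}(y)}$ is within $\delta_{j-1}+\delta_{j-2}/2\le\delta_{j-2}$ of every point of $A_{Q_j(y)}$. These sets therefore converge to a point $g(y)$, and
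\[
d(x,g(y))\le2\delta_{j-2}\qquad\text{for all }x\in A_{Q_j(y)}.
\]
By continuity, $f(g(y))=y$. For $y,y'\in G$ we obtain
\begin{align}
d(g(y),g(y'))&\le4\delta_{j-2}&&\text{if }Q_j(y)=Q_j(y'),\ j\ge-1,\label{eq:same}\\
\dist(g(y'),F_y)&\le3\delta_{j-2}&&\text{if }|y-y'|\le b^{-j},\ j\ge0.\label{eq:persist}
\end{align}
The second estimate follows from the claim, applied to the cluster $A_{Q_j(y')}$ and the fiber $F_y$.

The map $g$ can jump across the boundary of a cube. By~\eqref{eq:persist}, it can only jump from one point of a fiber to the vicinity of another, and this restricts the possible sizes of the jumps. Call $j\ge0$ \emph{critical} for $y\in G$ if $F_y$ contains two points whose distance lies in $[\delta_{j-2},8\delta_{j-3}]$. This is a Borel condition on $y$, and it does not involve $t$. Each pair of points accounts for at most five values of $j$, so at most $b^2$ values are critical for a given $y$.

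Let $\eta=\eps/(8kb^2)$. Let $G'$ be the set of $y\in G$ such that
\[
\dist(y,\partial Q_j(y))>\eta b^{-j}\qquad\text{for every $j$ that is critical for $y$.}
\]
If $t$ is uniformly distributed, a given $y\in G$ lies outside $G'$ with probability at most $b^2\cdot2k\eta=\eps/4$. By Fubini's theorem we can fix $t$ so that $|G'|\ge1-\eps/2$.

Let $y,y'\in G'$ be distinct, and put $s=d(g(y),g(y'))$. By~\eqref{eq:same} with $j=-1$ we have $s\le4\delta_{-3}$. So there is $j\ge0$ with
\[
4\delta_{j-2}<s\le4\delta_{j-3},
\]
and then $Q_j(y)\ne Q_j(y')$, again by~\eqref{eq:same}. Suppose that $|y-y'|\le\eta b^{-j}$. By~\eqref{eq:persist} there is $x\in F_y$ with $d(x,g(y'))\le3\delta_{j-2}$, and hence
\[
\delta_{j-2}<d(x,g(y))\le7\delta_{j-3}.
\]
Thus $j$ is critical for $y$. But $y$ is within $\eta b^{-j}$ of $\partial Q_j(y)$, which contradicts $y\in G'$. We conclude that $|y-y'|>\eta b^{-j}$, and so
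\[
s\le4\delta_{j-3}\le Cb^4\eta^{-1}|y-y'|\le CM^6\eps^{-7}|y-y'|.
\]
The lower bound for $s$ holds because $f$ is $1$-Lipschitz. It remains to take for $D$ a compact subset of $G'$ with $|D|\ge1-\eps$.
\end{proof}

The following consequence strengthens the classical inequality of Besicovitch for the volume of a cube.

\begin{corollary}
Let $Y$ be a compact metric space with $\Ha^k(Y)\le M$, and let $h:Y\to I^k$ be continuous and essential. Suppose that the preimages of opposite faces of $I^k$ are at distance at least $1$. Then $Y$ contains a $k$-dimensional $C(k,M)$-piece of size $1$. In particular, this holds for $I^k$ with any compatible metric of volume at most $M$ in which opposite faces are at distance at least $1$.
\end{corollary}

\begin{proof}
Let $f_i(x)=\min\{1,\dist(x,\{h_i=0\})\}$. The map $f=(f_1,\dots,f_k)$ is $\sqrt k$-Lipschitz. On $h^{-1}(\partial I^k)$, the linear homotopy from $h$ to $f$ stays in $\partial I^k$. By Borsuk's homotopy extension theorem, $f$ is essential. We apply Theorem~\ref{thm:section} after multiplying the metric by $\sqrt k$.
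\end{proof}

\section{Width}

In this section we replace the essential map by an intrinsic condition. The result concerns a single scale. Applied to all balls, it shows that a complete Ahlfors $k$-regular space with $W_{k-1}(\overline B(x,r))\ge r/A$ for all $x$ and all $r$ below the diameter is uniformly $k$-rectifiable.

\begin{theorem}\label{thm:width}
Let $Y$ be a compact metric space, $r>0$ and $A\ge1$. Suppose that $W_{k-1}(Y)\ge r/A$, and that for each $0<s\le r$ the space $Y$ can be covered by at most $A(r/s)^k$ balls of radius $s$. Then $Y$ contains a $k$-dimensional $C(k,A)$-piece of size $r$.
\end{theorem}

\begin{proof}
We may assume that $r=1$. The covering condition gives $\Ha^k(Y)\le CA$. Let $w=1/(10A)$, and cover $Y$ by balls $B(p_i,w)$, $1\le i\le N$, with $N\le Aw^{-k}$. Put $u_i=d(\cdot,p_i)/w$. For $0<\eta<1/3$, define a continuous function $\chi$ on $\R$ by
\[
\chi(m+\tau)=m+\min\{1,\tau/\eta\},\qquad m\in\Z,\quad0\le\tau\le1.
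\]
Let $t_1,\dots,t_N$ be independent and uniformly distributed in $[0,1]$, and let $v:Y\to\R^N$ have coordinates $v_i=\chi(u_i-t_i)$.

Cover $Y$ by at most $A(\eta w)^{-k}$ balls of radius $\eta w$. On one such ball, $v_i$ takes a noninteger value with probability at most $3\eta$. Hence the probability that $v(x)$ has $k+1$ noninteger coordinates for some $x\in Y$ is at most
\[
A(\eta w)^{-k}N^{k+1}(3\eta)^{k+1}.
\]
This is less than $1$ for a suitable $\eta=\eta(k,A)$. We can thus fix the $t_i$ so that $v$ is a $C$-Lipschitz map into the $k$-skeleton of the unit cubical grid of $\R^N$.

We claim that $v:v^{-1}(\sigma)\to\sigma$ is essential for some $k$-face $\sigma$. If not, we can modify $v$ on each set $v^{-1}(\sigma)$ and obtain a continuous map $v'$ into the $(k-1)$-skeleton with $|v'-v|_\infty\le1$. Triangulate this skeleton so that the open stars of the vertices have diameter at most $1$. Their preimages under $v'$ form an open cover of $Y$ in which no point lies in more than $k$ sets.

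Let $x$ and $x'$ belong to the same set of this cover. Since $|\chi(\tau)-\tau|\le1$, we have $|u_i(x)-u_i(x')|\le5$ for all $i$. Choosing $i$ with $x\in B(p_i,w)$, we get $d(x,x')\le7w$. This contradicts $W_{k-1}(Y)\ge10w$, and the claim follows.

We now multiply the metric by the Lipschitz constant of $v$ and apply Theorem~\ref{thm:section} to $v:v^{-1}(\sigma)\to\sigma$ with $\eps=1/2$.
\end{proof}

We do not know whether the covering condition in Theorem~\ref{thm:width} can be weakened to $\Ha^k(Y)\le Ar^k$.

\section{Quasiminimal sets of arbitrary codimension}\label{sec:almgren}

In this section $X$ is complete, doubling and Lipschitz $(k-1)$-connected, $\Om\subset X$ is open, and $S\subset\Om$ is a relatively closed set of locally finite $\Ha^k$-measure. We write $S^*$ for the support in $\Om$ of the restriction of $\Ha^k$ to $S$. Note that $\Ha^k(S\setminus S^*)=0$.

\begin{definition}
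A \emph{deformation of $S$} in an open ball $B$ is a continuous map $\varphi:S\to X$ that is the identity on $S\setminus B$, maps $S\cap B$ into $B$, and is locally Lipschitz on $S\cap B$. The set $S$ is \emph{$K$-quasiminimal in $\Om$} if
\begin{equation}\label{eq:qm}
\Ha^k(S\cap B)\le K\,\Ha^k(\varphi(S\cap B))
\end{equation}
for every ball $B$ with $\overline B\subset\Om$ and every deformation $\varphi$ of $S$ in $B$.
\end{definition}

For example, let $1\le h\le K$ be a Borel function, and let $S_0$ minimize $\int_{S_0\setminus\Sigma}h\,d\Ha^k$, with finite value, among compact sets that span a compact set $\Sigma$ in Reifenberg's homological sense. Then $S_0\setminus\Sigma$ is $K$-quasiminimal in $X\setminus\Sigma$, since every continuous image of $S_0$ that fixes $\Sigma$ also spans $\Sigma$.

In $\R^n$, the definition of Almgren used in~\cite{DS3} admits only Lipschitz deformations, and implies~\eqref{eq:qm} for these with a constant increased by $1$. We allow locally Lipschitz ones because of the lack of Lipschitz extensions in spaces such as $\mathbb H^n$. When $X$ is Lipschitz $m$-connected for every $m$, we will see that Lipschitz deformations suffice.

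Quasiminimality enters the proof only through the next lemma.

\begin{lemma}\label{lem:def}
Let $S$ be $K$-quasiminimal in $\Om$. There are positive constants $C,a,c,\eps$, depending only on $k$, $K$ and the constants of $X$, with the following properties. Let $B=B(x_0,r)$ with $\overline B\subset\Om$, let $0<s\le r/4$, and put $m(t)=\Ha^k(S\cap B(x_0,t))$.
\begin{enumerate}
\item[(i)] We have $m(r)\le C\big(m(r)-m(r-2s)\big)+Cs^k(r/s)^a$.
\item[(ii)] If $m(r)\le\eps s^k$, then $m(r)\le C\big(m(r)-m(r-2s)\big)$.
\item[(iii)] If $W_{k-1}(S^*\cap\overline B)<cs/10$, and if $\Ha^k(S\cap B(x,t))\ge\gamma t^k$ for some $\gamma\in(0,1]$ and all $x\in S^*\cap B$ and $0<t\le s$, then
\[
m(r)\le C\gamma^{-1}\big(m(r)-m(r-3s)\big).
\]
\end{enumerate}
If $X$ is Lipschitz $m$-connected for every $m$, it is enough to assume~\eqref{eq:qm} for Lipschitz deformations.
\end{lemma}

\begin{proof}
We construct a random deformation that factors through the $k$-skeleton of a cubical complex.

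\emph{The cover.} Let $0<c\le1/100$ be a constant to be fixed below, and put
\[
\rho(x)=c\min\{s,r-d(x,x_0)\},\qquad x\in B.
\]
Choose balls $B_i=B(p_i,\rho_i)$, $i\in\mathcal I$, with $p_i\in S\cap B$ and $\rho_i=\rho(p_i)$, that cover $S\cap B$ while the balls $\frac15B_i$ are disjoint. Each $3B_i$ lies in $B$. Since $\rho$ is $c$-Lipschitz and $X$ is doubling, $3B_i$ meets at most $N$ of the balls $3B_j$, and for these $\rho_i/2\le\rho_j\le2\rho_i$. Here $N$ depends only on the doubling constant.

Call $i$ \emph{inner} if $d(p_i,x_0)<r-s$, in which case $\rho_i=cs$. If $2B_i$ meets $B(x_0,r-2s)$, then $i$ is inner. If $i$ is inner, then $2B_i\subset B(x_0,r-s/2)$.

\emph{The complex.} Let $\K$ consist of those faces of the cube $[0,1]^{\mathcal I}$ on which some coordinate is identically $1$, and for which the balls $2B_i$ of the coordinates that are not identically $0$ have a common point. We give $\K$ the supremum metric and write $\K^l$ for its $l$-skeleton. Let $\K_i$ be the union of the boundedly many faces on which the $i$th coordinate is not identically $0$.

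For a vertex $e$ of $\K$, put $\psi(e)=p_i$ for some $i$ with $e_i=1$. By Lipschitz connectivity we extend $\psi$, one skeleton at a time, to a map $\psi:\K^k\to X$ such that
\begin{equation}\label{eq:psi}
\text{$\psi$ is $C\rho_i$-Lipschitz on $\K_i\cap\K^k$ and maps it into $B(p_i,C\rho_i)$.}
\end{equation}
To pass from single faces to $\K_i\cap\K^k$, note that two points at distance $\delta<1$, lying in faces $\sigma$ and $\sigma'$, are both within $\delta$ of a point of $\sigma\cap\sigma'$. The constant in~\eqref{eq:psi} does not depend on $c$.

\emph{The deformation.} Let $t_i$, $i\in\mathcal I$, be independent and uniformly distributed in $[1/4,1/2]$, and let $0<\eta_i<1/4$. Put
\[
u_i=\min\{1,(2-d(\cdot,p_i)/\rho_i)_+\},\qquad v_i=\min\{1,(u_i-t_i)_+/\eta_i\}.
\]
Then $v_i=1$ on $B_i$, $v_i>0$ on $\frac54B_i$, and $v_i=0$ outside $2B_i$. Hence $v=(v_i)$ maps $S\cap B$ into $\K$, and $S\cap\frac54B_i$ into $\K_i$.

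For a finite set $J\subset\mathcal I$, let $u_J=(u_j)_{j\in J}$ and $S_J=S\cap\bigcap_{j\in J}\overline B(p_j,2\rho_j)$. Let $\mathcal E_J$ be the event that some $x\in S\cap B$ has $0<v_j(x)<1$ for all $j\in J$. On this event $(t_j)_{j\in J}$ is within $\max_{j\in J}\eta_j$ of the compact set $u_J(S_J)$ in each coordinate. So
\begin{equation}\label{eq:prob}
\limsup\mathbb P(\mathcal E_J)\le4^{\#J}|u_J(S_J)|\qquad\text{as }\max_{j\in J}\eta_j\to0.
\end{equation}
The right-hand side vanishes if $\#J=k+1$, because $\Ha^k(S_J)<\infty$. Each index lies in only finitely many sets $J$ with $S_J\ne\emptyset$. We can therefore choose the $\eta_i$ so small that, with probability at least $9/10$, none of the events $\mathcal E_J$ with $\#J=k+1$ occurs. In that case $v(S\cap B)\subset\K^k$, and we define $\varphi=\psi\circ v$ on $S\cap B$ and $\varphi(x)=x$ on $S\setminus B$. By~\eqref{eq:psi},
\begin{equation}\label{eq:move}
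d(\varphi(x),x)\le C\rho(x)\qquad\text{for }x\in S\cap B,
\end{equation}
with $C$ independent of $c$. We fix $c$ so that $Cc<1$. Then $\varphi$ is a deformation of $S$ in $B$.

\emph{The mean measure of the image.} We claim that for every Borel set $Z\subset S\cap B$, and whatever the $\eta_i$ are,
\begin{equation}\label{eq:mean}
\mathbb E^*\sum_i\rho_i^k\,\Ha^k(v(Z\cap B_i))\le C\,\Ha^k(Z),
\end{equation}
where $\mathbb E^*$ is the upper expectation. On $B_i$ at most $N$ coordinates $v_j$ are not identically zero, and the corresponding $u_j$ are $2/\rho_i$-Lipschitz. Let $Z'\subset Z\cap B_i$ have diameter at most $\delta\rho_i$, where $\delta>0$ is smaller than these $\eta_j$. The function $v_j$ is constant on $Z'$ unless $t_j$ falls in an interval of length $3\eta_j$. If it does, then $v_j(Z')$ can be covered by at most $3/\eta_j$ intervals of length $\delta$. By independence, $v(Z')$ can be covered by cubes of side $\delta$ whose expected number is at most $37^N$. We apply this to finer and finer covers of $Z\cap B_i$ and use Fatou's lemma. Summation over $i$ then gives~\eqref{eq:mean}.

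By~\eqref{eq:psi} and Markov's inequality, for a given $Z$ we have
\begin{equation}\label{eq:outer}
\Ha^k(\varphi(Z))\le C\,\Ha^k(Z),
\end{equation}
with $\varphi$ well defined, with probability at least $8/10$. We also have $\Ha^k(\varphi(S\cap B_i))\le C\rho_i^k$ for each $i$, since $v(S\cap B_i)\subset\K_i\cap\K^k$.

\emph{Proof of} (i). We use~\eqref{eq:outer} for $Z=(S\cap B)\setminus B(x_0,r-2s)$. The rest of $S\cap B$ is covered by the balls $B_i$ with $i$ inner. By doubling there are at most $C(r/s)^a$ of these, and each contributes at most $Cs^k$ to the measure of the image. Now (i) follows from~\eqref{eq:qm}.

\emph{Proof of} (ii). Summing over the sets $J$ of $k$ inner indices, we have
\[
\sum_J4^k|u_J(S_J)|\le Cs^{-k}\sum_J\Ha^k(S_J)\le Cs^{-k}m(r).
\]
If $\eps$ is small and $m(r)\le\eps s^k$, then~\eqref{eq:prob} lets us decrease the $\eta_i$ so that, with probability at least $9/10$, none of these events $\mathcal E_J$ occurs. Then $v$ maps $S\cap B(x_0,r-2s)$ into $\K^{k-1}$, and $\psi(\K^{k-1})$ is $\Ha^k$-null. We estimate the image of the remaining part as in (i).

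\emph{Proof of} (iii). Take a finite open cover $\{O_l\}$ of $S^*\cap\overline B$ by nonempty sets of diameter at most $cs/10$, with no point in more than $k$ of the sets. Choose points $x_l\in O_l$ and a subordinate Lipschitz partition of unity $\{\lambda_l\}$. For inner $i$ define
\[
u_i'=\sum_lu_i(x_l)\lambda_l\qquad\text{on }S^*\cap\overline B.
\]
Then $|u_i'-u_i|\le1/10$, and we extend $u'_i$ to a Lipschitz function on $X$ with the same bound. We repeat the construction with $u_i'$ in place of $u_i$ for inner $i$. The stated properties of $v$ and the estimates~\eqref{eq:prob} and~\eqref{eq:move} remain valid.

If $J$ consists of $k$ inner indices, then $u_J'(S^*\cap\overline B)$ lies in finitely many simplices of dimension at most $k-1$. As $S\setminus S^*$ is $\Ha^k$-null, $|u'_J(S_J)|=0$. As in (ii), we can thus arrange that $\varphi(S\cap B(x_0,r-2s))$ is $\Ha^k$-null. On $Z=(S\cap B)\setminus B(x_0,r-s/2)$ the inner coordinates of $v$ vanish, so~\eqref{eq:outer} still applies to this set.

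The null set $(S\cap B)\setminus S^*$ has a null image. What remains is the part of $S^*$ in $B(x_0,r-s/2)\setminus B(x_0,r-2s)$. Each ball $B_i$ that meets it contributes at most
\[
C\rho_i^k\le C\gamma^{-1}\Ha^k(S\cap2B_i)
\]
to the measure of the image. The balls $2B_i$ in question have bounded overlap and lie in $B\setminus B(x_0,r-3s)$. Together with~\eqref{eq:qm} this proves (iii).

Finally, suppose that $X$ is Lipschitz $m$-connected for every $m$. Then $\psi$ extends to all of $\K$ with the estimates~\eqref{eq:psi}. We use the formula above for $v_i$ only for the finitely many $i$ with $\rho_i\ge cs/4$, and put $v_i=u_i$ for the others. Nothing changes on $B(x_0,r-s/2)$, and~\eqref{eq:move}, \eqref{eq:mean} and~\eqref{eq:outer} still hold. So do the proofs of (i)--(iii). The Lipschitz constants of $\varphi$ on the sets $S\cap\frac54B_i$ are now bounded uniformly in $i$. In view of~\eqref{eq:move}, $\varphi$ is Lipschitz on $S$.
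\end{proof}

\begin{theorem}\label{thm:almgren}
Let $X$ be complete, doubling and Lipschitz $(k-1)$-connected, and let $S$ be $K$-quasiminimal in $\Om\subset X$. Then $S^*$ is uniformly $k$-rectifiable in $\Om$, with a constant that depends only on $k$, $K$ and the constants of $X$. If $X$ is Lipschitz $m$-connected for every $m$, it is enough to assume~\eqref{eq:qm} for Lipschitz deformations.
\end{theorem}

\begin{proof}
Let $x_0\in S^*$ and $\overline B(x_0,R)\subset\Om$. We keep the notation of Lemma~\ref{lem:def}, and put $\vartheta=1-1/C$, where $C>1$ is the constant there.

We begin with the upper bound for the measure. Choose $\tau\in(1/2,1)$ with $\vartheta<\tau^a$, and let $r_j=R(1-\tau^j/2)$. Part (i) of the lemma, with $r=r_{j+1}$ and $2s=r_{j+1}-r_j$, gives
\[
m(r_j)\le\vartheta\,m(r_{j+1})+CR^k\tau^{-ja}.
\]
Since $m(R)<\infty$, iteration yields $m(R/2)\le CR^k$.

For the lower bound, let $\kappa=(1-\vartheta^{1/k})/8$ and $s_j=\kappa\vartheta^{j/k}R$. Define $r_0=R$ and $r_{j+1}=r_j-2s_j$, so that $r_j\ge3R/4$ for all $j$. Suppose that $m(R)\le\eps\kappa^kR^k$. By induction and part (ii),
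\[
m(r_j)\le\vartheta^jm(R)\le\eps s_j^k\qquad\text{for all }j.
\]
Hence $m(R/2)=0$, which contradicts $x_0\in S^*$. Thus $m(R)\ge\eps\kappa^kR^k$.

Now assume that $\overline B(x_0,4R)\subset\Om$, and let $Y=S^*\cap\overline B(x_0,R)$. The two bounds just proved show that $Y$ can be covered by $C(R/s)^k$ balls of radius $s$, for each $s\le R$. Let $q$ be a positive integer and $s=R/(6q)$. Among the radii $r=R/2+3js$, $1\le j\le q$, there is one for which
\[
m(r)-m(r-3s)\le m(R)/q\le CR^k/q,
\]
whereas $m(r)\ge R^k/C$. If $q$ is a sufficiently large constant, the conclusion of part (iii) fails. Therefore $W_{k-1}(Y)\ge cs/10\ge R/C$. By Theorem~\ref{thm:width}, $Y$ contains a $C$-piece of size $R$. This completes the proof.
\end{proof}

\section{Quasiminimal boundaries in metric manifolds}

We turn to the quasiminimal sets of~\cite{KKLS}. The ambient space is no longer assumed to be Lipschitz connected, so the deformations of the previous section are not available. The lower bound for the width will come from duality instead.

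\begin{lemma}\label{lem:sep}
Let $X$ be a complete doubling metric space that is a topological $n$-manifold, $n\ge2$, and is linearly locally contractible with constant $A$. There is $C=C(A,n)$ with the following property. Let $0<s\le r<\diam(X)/C$ and $R=4Ar$. Let $\Sigma\subset X$ be closed, and let $p,q\in B(x,r)$ lie in different components of $B(x,R)\setminus\Sigma$, at distance at least $s$ from $\Sigma$. Then
\[
W_{n-2}(\Sigma\cap\overline B(x,R))\ge s/C.
\]
\end{lemma}

\begin{proof}
All homology and cohomology groups have coefficients in $\Z/2$. Put $B=B(x,R)$, and consider the compact pairs $(S,T)\subset(S',T')$ given by
\begin{align*}
S&=\Sigma\cap\overline B(x,R),&T&=S\setminus B,\\
S'&=\overline B(x,2R)\setminus\big(B(p,s/2)\cup B(q,s/2)\big),&T'&=S'\setminus B(x,R/2).
\end{align*}
Join $p$ to $q$ by a path in $B(x,Ar)$. This path defines a class in $H_1(X\setminus T',X\setminus S')$. By excision,
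\[
H_1(X\setminus T,X\setminus S)\cong H_1(B,B\setminus\Sigma).
\]
The image of the class in this group is not zero, since its boundary $[p]+[q]$ is not zero in $H_0(B\setminus\Sigma)$. For compact pairs in an $n$-manifold there is a duality isomorphism $H_1(X\setminus T,X\setminus S)\cong\check H^{n-1}(S,T)$, natural under inclusions~\cite[Theorem~6.2.17]{Sp}. It follows that the restriction map
\begin{equation}\label{eq:restr}
\check H^{n-1}(S',T')\to\check H^{n-1}(S,T)
\end{equation}
is not zero.

Suppose that $S$ has a finite open cover by nonempty sets $O_l$ of diameter at most $w$, with no point in more than $n-1$ of them. Its nerve $P$ has dimension at most $n-2$. Let $P_T$ be the subcomplex formed by the simplices whose sets have a common point in $T$. A partition of unity gives a map $\kappa:(S,T)\to(P,P_T)$.

Send the vertex $l$ of $P$ to a point of $O_l$, and extend by (L1) to a map $\psi:P\to X$. Then $\psi(P)$ and $\psi(P_T)$ are within distance $Cw$ of $S$ and $T$, respectively, and $\psi\circ\kappa$ is $Cw$-close to the inclusion of $S$. By (L2) these two maps are joined by a homotopy with tracks of diameter at most $Cw$.

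If $w$ is a small enough multiple of $s$, then $\psi$ maps $(P,P_T)$ into $(S',T')$, and the homotopy is one of maps $(S,T)\to(S',T')$. Then~\eqref{eq:restr} factors through $H^{n-1}(P,P_T)=0$, which is a contradiction.
\end{proof}

Let $X$ be a complete metric space with a doubling measure $\mu$ that supports a $(1,1)$-Poincar\'e inequality, and let $P(E,\cdot)$ denote the perimeter measure of a Borel set $E$ of finite perimeter. Following~\cite{KKLS}, we say that $E$ has a \emph{$K$-quasiminimal boundary surface} in an open set $\Om$ if
\[
P(E,U)\le K\,P((E\cup F)\setminus G,U)
\]
for all open $U\Subset\Om$ and all Borel sets $F,G\Subset U$. We always use the representative of $E$ for which every ball centered on $\partial E$ meets both $E$ and $X\setminus E$ in positive measure.

By~\cite[Theorem~4.2, Lemma~5.1 and Theorem~5.2]{KKLS}, such a set has the following properties, with $C$ depending only on $K$ and the constants of $X$. If $x\in\Om\cap\partial E$, $0<r<\diam(X)/C$ and $B(x,Cr)\subset\Om$, then
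\begin{equation}\label{eq:per}
\frac{\mu(B(x,r))}{Cr}\le P(E,B(x,r))\le C\,\frac{\mu(B(x,r))}{r},
\end{equation}
and there are $p,q\in B(x,r)$ with
\begin{equation}\label{eq:cork}
B(p,r/C)\subset E\qquad\text{and}\qquad B(q,r/C)\subset X\setminus E.
\end{equation}

Recall that $\mu$ is \emph{Ahlfors $n$-regular} if $\mu(B(x,r))$ is comparable to $r^n$ for all $x\in X$ and $0<r<\diam(X)$. By a theorem of Semmes~\cite{Se1}, the Poincar\'e inequality in the next statement follows from the other hypotheses when $X$ is connected and orientable.

\begin{theorem}\label{thm:boundary}
Let $X$ be a complete, linearly locally contractible topological $n$-manifold, $n\ge2$, with an Ahlfors $n$-regular measure that supports a $(1,1)$-Poincar\'e inequality. If $E$ has a $K$-quasiminimal boundary surface in $\Om\subset X$, then $\Om\cap\partial E$ is uniformly $(n-1)$-rectifiable in $\Om$. The constant depends only on $n$, $K$ and the constants of $X$.
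\end{theorem}

\begin{proof}
Let $x\in\Om\cap\partial E$ and $0<R<\diam(X)/C$ with $B(x,CR)\subset\Om$, where $C$ is large. Put $Y=\partial E\cap\overline B(x,R)$.

Let $0<s\le R$, and take a maximal $s$-separated subset of $Y$. The balls of radius $s/2$ centered at its points are disjoint and lie in $B(x,2R)$. By~\eqref{eq:per} each of them carries perimeter at least $s^{n-1}/C$, while $P(E,B(x,2R))\le CR^{n-1}$. Hence $Y$ can be covered by $C(R/s)^{n-1}$ balls of radius $s$. In particular, $\Ha^{n-1}(Y)\le CR^{n-1}$.

Let $p$ and $q$ be given by~\eqref{eq:cork} with $r=R/(4A)$, where $A$ is the contractibility constant. These points lie in different components of $X\setminus\partial E$, at distance at least $R/C$ from $\partial E$. Lemma~\ref{lem:sep} gives $W_{n-2}(Y)\ge R/C$. By Theorem~\ref{thm:width} with $k=n-1$, the set $Y$ contains a $C$-piece of size $R$.
\end{proof}

\begin{remark}
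The proof uses only the Ahlfors regularity of $\partial E$ and the two balls in~\eqref{eq:cork}. It therefore shows that, in any space as in Lemma~\ref{lem:sep}, a closed Ahlfors $(n-1)$-regular set is uniformly rectifiable if every ball centered on it contains two balls of comparable radius in different complementary components. In $\R^n$ this is the theorem on Semmes surfaces from~\cite{Da,DJ}.
\end{remark}

\section{Strong $A_\infty$-weights}

Let $n\ge2$, and write $B_e(x,r)$ for Euclidean balls in $\R^n$. A weight $\omega$ is a \emph{strong $A_\infty$-weight}~\cite{DS2} if $d\mu=\omega\,dx$ is a doubling measure and there is a metric $d$ on $\R^n$ with
\begin{equation}\label{eq:strong}
C^{-1}\mu(B_e(x,|x-y|))\le d(x,y)^n\le C\mu(B_e(x,|x-y|)).
\end{equation}
This metric induces the Euclidean topology. The space $(\R^n,d,\mu)$ is Ahlfors $n$-regular and supports a $(1,1)$-Poincar\'e inequality~\cite[Proposition~6.10]{KKLS}.

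\begin{theorem}\label{thm:strong}
Let $\omega$ be a strong $A_\infty$-weight, and let $E$ have a $K$-quasiminimal boundary surface in an open subset $\Om$ of $(\R^n,d,\mu)$. Then $\Om\cap\partial E$ is uniformly $(n-1)$-rectifiable in $\Om$ with respect to $d$. The constant depends only on $n$, $K$, the doubling constant of $\mu$ and the constant in~\eqref{eq:strong}.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:boundary}, we only have to check completeness and linear local contractibility. Fix $x\in\R^n$ and $r>0$, and let
\[
\varrho=\sup\{|x-y|:d(x,y)<r\}.
\]
Since $\mu(\R^n)=\infty$, it follows from~\eqref{eq:strong} that $\varrho<\infty$. Thus closed $d$-balls are compact, and $d$ is complete. Choose $y$ with $d(x,y)<r$ and $|x-y|>\varrho/2$. If $|z-x|\le\varrho$, then
\[
d(x,z)^n\le C\mu(B_e(x,2|x-y|))\le Cd(x,y)^n\le Cr^n.
\]
So $B(x,r)$ lies in a closed Euclidean ball, which in turn lies in $B(x,Cr)$. Hence $B(x,r)$ is contractible in $B(x,Cr)$.
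\end{proof}

\begin{remark}
The metric $d$ cannot be replaced by the Euclidean metric in Theorem~\ref{thm:strong}. Let $F$ be a quasiconformal map of the plane that takes an arc of the von Koch snowflake into a line, and let $\omega$ be its Jacobian. Then $\omega$ is a strong $A_\infty$-weight with $d(x,y)=|F(x)-F(y)|$, and $F$ is a measure preserving isometry of $(\R^2,d,\mu)$ onto the Euclidean plane. The preimage of a half-plane bounded by that line minimizes perimeter locally, yet its boundary has Euclidean dimension greater than $1$. This explains why the Euclidean rectifiability theorem~\cite[Theorem~7.5]{KKLS} has to exclude a part of the boundary.
\end{remark}

\begin{thebibliography}{KKLS}

\bibitem[AK1]{AK1} L.~Ambrosio and B.~Kirchheim. {\it Currents in metric spaces,} Acta Math. {\bf 185} (2000), 1--80.

\bibitem[AK2]{AK2} L.~Ambrosio and B.~Kirchheim. {\it Rectifiable sets in metric and Banach spaces,} Math. Ann. {\bf 318} (2000), 527--555.

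\bibitem[BMW]{BMW} G.~Basso, D.~Marti and S.~Wenger. {\it Geometric and analytic structures on metric spaces homeomorphic to a manifold,} Duke Math. J. (2025).

\bibitem[Ba]{Ba} D.~Bate. {\it Purely unrectifiable metric spaces and perturbations of Lipschitz functions,} Acta Math. {\bf 224} (2020), 1--65.

\bibitem[BHS]{BHS} D.~Bate, M.~Hyde and R.~Schul. {\it Uniformly rectifiable metric spaces,} arXiv:2306.12933.

\bibitem[BW]{BW} D.~Bate and J.~Weigt. {\it Alberti representations, rectifiability of metric spaces and higher integrability of measures satisfying a PDE,} preprint (2025).

\bibitem[Car]{Car} {\it Blow-ups and rectifiability of sets of finite perimeter in Carnot groups,} preprint (2026), arXiv:2612.39469.

\bibitem[Da]{Da} G.~David. {\it Morceaux de graphes lipschitziens et int\'egrales singuli\`eres sur une surface,} Rev. Mat. Iberoamericana {\bf 4} (1988), 73--114.

\bibitem[DJ]{DJ} G.~David and D.~Jerison. {\it Lipschitz approximation to hypersurfaces, harmonic measure, and singular integrals,} Indiana Univ. Math. J. {\bf 39} (1990), 831--845.

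\bibitem[DS1]{DS1} G.~David and S.~Semmes. {\it Quasiminimal surfaces of codimension 1 and John domains,} Pacific J. Math. {\bf 183} (1998), 213--277.

\bibitem[DS2]{DS2} G.~David and S.~Semmes. {\it Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings,} in Analysis and partial differential equations, Dekker (1990), 101--111.

\bibitem[DS3]{DS3} G.~David and S.~Semmes. {\it Uniform rectifiability and quasiminimizing sets of arbitrary codimension,} Mem. Amer. Math. Soc. {\bf 144} (2000), no.~687.

\bibitem[GCD]{GCD} G.~C.~David. {\it Bi-Lipschitz pieces between manifolds,} Rev. Mat. Iberoam. {\bf 32} (2016), 175--218.

\bibitem[DL]{DL} G.~C.~David and E.~Le Donne. {\it A note on topological dimension, Hausdorff measure, and rectifiability,} Proc. Amer. Math. Soc. {\bf 148} (2020), 4299--4304.

\bibitem[Fe]{Fe} H.~Federer. {\it Geometric measure theory,} Springer (1969).

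\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman. {\it Dimension theory,} Princeton University Press (1941).

\bibitem[HVV]{HVV} M.~Hyde, M.~Villa and I.~Y.~Violo. {\it Ricci curvature bounded below and uniform rectifiability,} arXiv:2311.09907.

\bibitem[JS]{JS} R.~L.~Jerrard and H.~M.~Soner. {\it Functions of bounded higher variation,} Indiana Univ. Math. J. {\bf 51} (2002), 645--677.

\bibitem[Jo]{Jo} P.~W.~Jones. {\it Lipschitz and bi-Lipschitz functions,} Rev. Mat. Iberoamericana {\bf 4} (1988), 115--121.

\bibitem[JKV]{JKV} P.~W.~Jones, N.~H.~Katz and A.~Vargas. {\it Checkerboards, Lipschitz functions and uniform rectifiability,} Rev. Mat. Iberoamericana {\bf 13} (1997), 189--210.

\bibitem[KKLS]{KKLS} J.~Kinnunen, R.~Korte, A.~Lorent and N.~Shanmugalingam. {\it Regularity of sets with quasiminimal boundary surfaces in metric spaces,} J. Geom. Anal. {\bf 23} (2013), 1607--1640. Statement numbers refer to arXiv:1105.3058.

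\bibitem[KLR]{KLR} J.~Koivu, D.~Lu\v{c}i\'c and T.~Rajala. {\it Approximation by BV-extension sets via perimeter minimization in metric spaces,} arXiv:2305.02891.

\bibitem[La]{La} T.~J.~Laakso. {\it Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$,} Bull. London Math. Soc. {\bf 34} (2002), 667--676.

\bibitem[LS]{LS} U.~Lang and T.~Schlichenmaier. {\it Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions,} Int. Math. Res. Not. (2005), 3625--3655.

\bibitem[Pe]{Pe} P.~Petersen. {\it A finiteness theorem for metric spaces,} J. Differential Geom. {\bf 31} (1990), 387--395.

\bibitem[Se1]{Se1} S.~Semmes. {\it Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities,} Selecta Math. (N.S.) {\bf 2} (1996), 155--295.

\bibitem[Se2]{Se2} S.~Semmes. {\it On the nonexistence of bilipschitz parameterizations and geometric problems about $A_\infty$-weights,} Rev. Mat. Iberoamericana {\bf 12} (1996), 337--410.

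\bibitem[Sp]{Sp} E.~H.~Spanier. {\it Algebraic topology,} McGraw-Hill (1966).

\bibitem[WY]{WY} S.~Wenger and R.~Young. {\it Lipschitz extensions into jet space Carnot groups,} Math. Res. Lett. {\bf 17} (2010), 1137--1149.

\bibitem[Wh]{Wh} B.~White. {\it The deformation theorem for flat chains,} Acta Math. {\bf 183} (1999), 255--271.

\end{thebibliography}

\end{document}
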